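\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Cov}{Cov}
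\DeclareMathOperator{\Var}{Var}

\title{Integral Geometry for a Typical Rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rotation mean formula and the kinematic formula give the average size of the sum and of the intersection of two convex bodies in $\R^n$, one of which is rotated at random. In high dimensions, such an average could be dominated by exponentially rare rotations. This paper proves that it never is. For arbitrary convex bodies, a single random rotation satisfies both formulas with high probability, up to a factor that is polynomial in $n$. The same holds for every mixed volume, and a polynomial factor is unavoidable. It follows that the phase transitions that Lotz \& Tropp found for these averages occur for individual rotations, and that their central volumes obey the dimension formulas for subspaces in general position. The main ingredient is a bound on the barycenter of a volume-weighted rotation, obtained from a maximum principle.
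\end{abstract}

\maketitle

\section{Introduction}

In 1949, Onsager~\cite{Ons} explained why rod-shaped particles in a suspension line up. His argument rests on the volume that one rod excludes to another. This is the volume of a Minkowski sum, and it depends on the relative orientation of the rods.

The simplest instance involves two unit segments $K,M$ in the plane and a uniformly random rotation $O$. The area of $K+OM$ is the absolute sine of a uniform angle. We can report its average,
\begin{equation}\tag{A}
\E\,\mathrm{area}(K+OM)=2/\pi,
\end{equation}
or we can describe the rotation that is actually drawn:
\begin{equation}\tag{B}
\mathrm{area}(K+OM)\ge\alpha\quad\text{with probability at least $1-\alpha$.}
\end{equation}

Integral geometry supplies statements of Type~(A) for all convex bodies in all dimensions~\cite{SW}. When the dimension is large, there is no evident reason for a statement of Type~(B) to accompany them. For example, form the Cartesian product of $n/2$ copies of the planar problem, and rotate each plane independently. The mean volume is $(2/\pi)^{n/2}$, but the typical volume is $2^{-n/2+o(n)}$. The mean comes from an exponentially small set of rotations.

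Lotz \& Tropp~\cite{LT} asked how large the sum and the intersection of two randomly positioned convex bodies are in high dimensions. They proved that the classical integrals undergo sharp phase transitions, located by one summary parameter for each body. Their theorems concern the integrals, so they give no lower bound for a typical rotation.

This paper provides the statements of Type~(B). When the rotation is uniform on the full group, the phenomenon in the example cannot occur for any pair of convex bodies. \emph{The average over rotations can be removed from the rotation mean formula and the kinematic formula, at the price of a factor $n^C$.} No symmetry, smoothness, or special position is required. In particular, the volume radius of $K+OM$ is determined by the intrinsic volumes of $K$ and $M$, up to a relative error of order $(\log n)/n$.

\section{Mixed Volumes and Their Averages}

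This section collects the background. The main results appear in Sections~\ref{sec:main1} and~\ref{sec:main2}.

\subsection{Notation}

Convex bodies are compact and convex, but they may have empty interior. The unit ball $B\subset\R^n$ has volume $\kappa_n$ and surface area $\omega_n=n\kappa_n$, and we assume $n\ge2$. We write $V(K_1,\dots,K_n)$ for the mixed volume, and $K[k]$ stands for $k$ copies of $K$. The intrinsic volumes are $V_j(K)=\binom nj\kappa_{n-j}^{-1}V(K[j],B[n-j])$. The orthogonal projection of $K$ onto a subspace $E$ is $K|E$. See~\cite{Sch} for this material.

Matrices carry the Frobenius inner product $\ip\cdot\cdot$ and norm $\|\cdot\|$. The letters $c,C$ denote positive absolute constants that may change from line to line.

\subsection{Weighted Intrinsic Volumes}

For $0\le i\le n$, define
\[
a_i(K):=\frac{\omega_{n+1}}{\omega_{n-i+1}}V_i(K)
\quad\text{and}\quad
b_i(K):=\frac{\omega_{n+1}}{\omega_{n-i+1}}V_{n-i}(K).
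\]
These are the \emph{rotation volumes} and the \emph{rigid motion volumes} of~\cite{LT}, listed in reverse order. Their totals are $\mathring W(K):=\sum_ia_i(K)$ and $\bar W(K):=\sum_ib_i(K)$. For nonempty $K$, the \emph{central volumes} are
\[
\mathring\delta(K):=\sum_i i\,\frac{a_i(K)}{\mathring W(K)}
\quad\text{and}\quad
\bar\delta(K):=\sum_i i\,\frac{b_i(K)}{\bar W(K)}.
\]
The first plays the role of a dimension, and the second that of a codimension.

\begin{fact}[Mean Value Formulas]\label{fact:mean}
Let $O$ be uniform on $\SO(n)$ or on $\Or(n)$. For nonempty convex bodies in $\R^n$, for $k+l=n$, and for $0\le i\le n$,
\begin{align}
\E V(K_1,\dots,K_k,OM_1,\dots,OM_l)&=\kappa_n^{-1}V(K_1,\dots,K_k,B[l])\,V(M_1,\dots,M_l,B[k]);\label{eq:mean-mixed}\\
\E\, a_i(K+OM)&=\sum_{r=0}^ia_r(K)\,a_{i-r}(M);\label{eq:mean-rot}\\
\E\int_{\R^n}b_i(K\cap(OM+x))\,dx&=\sum_{r=0}^ib_r(K)\,b_{i-r}(M).\label{eq:mean-kin}
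\end{align}
\end{fact}

Equations~\eqref{eq:mean-rot} and~\eqref{eq:mean-kin} are the rotation mean formula and the kinematic formula~\cite[Thms.~6.1.1, 5.1.3]{SW}, normalized as in~\cite{LT}. Polarizing the case $i=n$ of~\eqref{eq:mean-rot} gives~\eqref{eq:mean-mixed}.

\begin{fact}[Lotz \& Tropp]\label{fact:LT}
For a nonempty convex body $K\subset\R^n$, the sequences $(a_i(K))$ and $(b_i(K))$ are log-concave with no internal zeros. If the distribution of $I$ is proportional to either sequence, then $\Prob\{|I-\E I|\ge t\}\le2e^{-t^2/(6n)}$ for $t\ge0$.
\end{fact}

This is a weak form of the results in~\cite[Sec.~3]{LT}. We use it only for Theorem~\ref{thm:phase}.

\section{Main Results I: Mixed Volumes}\label{sec:main1}

\subsection{Mixed Volumes Are Self-Averaging}

The central result states that~\eqref{eq:mean-mixed} remains nearly true without the expectation.

\begin{bigthm}[Mixed Volumes: Typical Rotation]\label{thm:mixed}
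Consider convex bodies $K_1,\dots,K_k$ and $M_1,\dots,M_l$ in $\R^n$, where $k+l=n$, for which the denominator below is positive. Draw $O$ uniformly from $\SO(n)$, and set
\[
Z:=\frac{\kappa_n\,V(K_1,\dots,K_k,OM_1,\dots,OM_l)}{V(K_1,\dots,K_k,B[l])\;V(M_1,\dots,M_l,B[k])}.
\]
Then $\E Z=1$, and
\[
\E Z^2\le n^C\quad\text{and}\quad\E Z^{-1/20}\le n^C.
\]
In particular, for $\alpha\in(0,1)$, we have $(\alpha/n)^C\le Z\le2/\alpha$ with probability at least $1-\alpha$.
\end{bigthm}

\noindent
The proof occupies Sections~\ref{sec:volfun}--\ref{sec:bary}. If the denominator is zero, then the numerator vanishes for every rotation.

Let $r_k(K)$ be the radius of the ball that has the same $k$th intrinsic volume as $K$, and put $r_0:=1$. Expand $\vol(K+OM)$ into mixed volumes, and take a union bound. With probability at least $1-1/n$,
\[
r_n(K+OM)=e^{O((\log n)/n)}\cdot\max_{0\le k\le n}\Big[\binom nk\,r_k(K)^k\,r_{n-k}(M)^{n-k}\Big]^{1/n}.
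\]

\begin{example}[Cubes: A Polynomial Factor Is Necessary]\label{ex:cubes}
Let $n=2k$, and let every $K_i$ and every $M_i$ be a $k$-dimensional cube. Then $Z$ is proportional to the absolute determinant of a $k\times k$ block of a uniform rotation. The squared determinant is distributed as a product of independent $\mathrm{Beta}(i/2,k/2)$ variables, $1\le i\le k$. By Stirling's formula, $\E Z^q$ has order $n^{q(q-1)/4}$ for each fixed $q>-1$. Thus $\E Z^2$ has order $\sqrt n$, and $Z=n^{-1/4+o(1)}$ in probability. Only the exponents in Theorem~\ref{thm:mixed} can be improved.
\end{example}

\begin{remark}[Related Work]
The earlier results for two randomly rotated bodies that we know are isomorphic. They control diameters or volume radii up to constant factors, hence volumes up to factors $C^n$, under hypotheses on the position or on the sections of the bodies~\cite{Mil,Ver}. If $M$ is a flat cube, then $V(K[k],OM[n-k])$ is proportional to the volume of a random projection of $K$. For this case, Paouris, Pivovarov \& Valettas~\cite{PPV} proved that the volume radius concentrates when $K$ is symmetric and $k$ is below a threshold that depends on $K$. See~\cite{PPZ} for the cube.

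There is also an analogy with matrices. The formula~\eqref{eq:mean-rot} resembles the finite free convolution of Marcus, Spielman \& Srivastava~\cite{MSS}. Theorem~\ref{thm:mixed} plays the part of Voiculescu's asymptotic freeness~\cite{Voi}.
\end{remark}

\subsection{Proof Strategy}

We reveal $O$ one column at a time, in a random basis. When $d$ columns remain, the mixed volume is a function on $\Or(d)$ of a special kind, which we call a volume function. We show that the next column changes its conditional mean by a factor whose variance is at most $C/d$. The product of the numbers $1+C/d$ is polynomial in $n$.

The variance bound reduces to one estimate. If a volume function is used as a probability density on $\Or(d)$, then its barycenter has norm at most $C/\sqrt d$. To prove this, we observe that the noncompact group $\Or(d,d)$ acts on volume functions, and we study a density whose barycenter is as large as possible. Maximality restricts the covariance of the matrix entries. A decomposition over the faces of a polytope restricts the mean of the $2\times2$ minors. These restrictions are incompatible with a large barycenter.

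Several ingredients have known antecedents. The face decomposition is a version of the formulas of Betke~\cite{Bet} and of Hug, Rataj \& Weil~\cite{HRW}. The maximum principle is modeled on the gradient estimate of Cheng \& Yau~\cite{CY}. Lemma~\ref{lem:det} is a relative of Yang's bound for fermionic density matrices~\cite{Yan}. Proving a global inequality from a low-order estimate for all conditional distributions is the theme of spectral independence~\cite{ALO}.

\section{Main Results II: Typical Phase Transitions}\label{sec:main2}

\subsection{The Formulas without the Average}

One random rotation serves for all indices and all dilations at once.

\begin{bigthm}[Rotation Means and Kinematics: Typical Rotation]\label{thm:formulas}
Consider nonempty convex bodies $K,M\subset\R^n$. For $\alpha\in(0,1)$, set $\Lambda:=(n/\alpha)^C$. A uniform $O\in\SO(n)$ has the following property with probability at least $1-\alpha$. For all $0\le i\le n$ and all $s,t>0$,
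\begin{align*}
\Lambda^{-1}\sum_{r=0}^ia_r(sK)\,a_{i-r}(tM)&\le a_i(sK+tOM)\le\Lambda\sum_{r=0}^ia_r(sK)\,a_{i-r}(tM);\\
\Lambda^{-1}\sum_{r=0}^ib_r(sK)\,b_{i-r}(tM)&\le\int_{\R^n}b_i(sK\cap(tOM+x))\,dx\le\Lambda\sum_{r=0}^ib_r(sK)\,b_{i-r}(tM).
\end{align*}
\end{bigthm}

\subsection{Dimension Formulas}

For subspaces in general position, dimensions add under sums and codimensions add under intersections, until they reach $n$. Lotz \& Tropp compared their phase transition for rotation means with the first of these rules. Both rules turn out to hold for the random bodies themselves. Define
\[
\mathring R(O):=\frac{\mathring W(K+OM)}{\mathring W(K)\,\mathring W(M)}
\quad\text{and}\quad
\bar R(O):=\int_{\R^n}\frac{\bar W(K\cap(OM+x))}{\bar W(K)\,\bar W(M)}\,dx.
\]
The means of these ratios are the quantities studied in~\cite{LT}.

\begin{bigthm}[Sums and Intersections: Phase Transition]\label{thm:phase}
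Consider nonempty convex bodies $K,M\subset\R^n$. Put $\mathring\Delta:=\mathring\delta(K)+\mathring\delta(M)$ and $\bar\Delta:=\bar\delta(K)+\bar\delta(M)$. A uniform $O\in\SO(n)$ has the following properties with probability at least $1-1/n$.
\begin{enumerate}
\item For $(R,\Delta)=(\mathring R,\mathring\Delta)$ and for $(R,\Delta)=(\bar R,\bar\Delta)$, and for all $t\ge0$,
\begin{align*}
\Delta\le n-C\sqrt n&\quad\text{implies}\quad R(O)\ge n^{-C};\\
\Delta\ge n+t&\quad\text{implies}\quad R(O)\le n^Ce^{-t^2/(24n)}.
\end{align*}
\item The sum satisfies
\[
\big|\mathring\delta(K+OM)-\min\{\mathring\Delta,n\}\big|\le C\sqrt{n\log n}.
\]
\item Assume $\dim K+\dim M\ge n$. Draw $x\in\R^n$ with density proportional to $\bar W(K\cap(OM+x))$. With probability at least $1-1/n$ over $x$,
\[
\big|\bar\delta(K\cap(OM+x))-\min\{\bar\Delta,n\}\big|\le C\sqrt{n\log n}.
\]
\end{enumerate}
\end{bigthm}

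\noindent
Theorems~\ref{thm:formulas} and~\ref{thm:phase} are proved in Section~\ref{sec:moving}.

\section{Volume Functions}\label{sec:volfun}

This section introduces a class of functions that is closed under conditioning, and it develops their basic properties. In Sections~\ref{sec:volfun}--\ref{sec:bary}, the matrix $O$ is uniform on the full orthogonal group unless stated otherwise.

\subsection{Setup}

Fix $m,d\ge1$ and polytopes $P_1,\dots,P_m\subset\R^{m+d}$. For $T\in\R^{(m+d)\times d}$, put
\[
\Phi(T):=V(P_1,\dots,P_m,[0,Te_1],\dots,[0,Te_d]).
\]
If $T$ has rank $d$ and range $E$, then~\cite[Thm.~5.3.1]{Sch} gives
\begin{equation}\label{eq:proj}
\Phi(T)=\frac{m!}{(m+d)!}\,\det(T^{\top}T)^{1/2}\;V(P_1|E^\perp,\dots,P_m|E^\perp).
\end{equation}
Otherwise $\Phi(T)=0$. Hence $\Phi(TS)=|\det S|\,\Phi(T)$ for $S\in\R^{d\times d}$. Moreover, $\Phi$ is a seminorm in each column, because mixed volumes are monotone and additive and $[0,x+y]\subset[0,x]+[0,y]$.

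\begin{definition}[Volume Function]
A \emph{volume function} on $\Or(d)$ has the form $Z(O)=\Phi(XO+Y)$, for some $m$, some polytopes, and some $X,Y\in\R^{(m+d)\times d}$. It is \emph{normalized} if $\E Z=1$. Its \emph{one-column marginal} is
\[
h(u,w):=\E[Z(O)\mid Ou=w]\quad\text{for unit vectors $u,w\in\R^d$.}
\]
\end{definition}

If $Z$ is a volume function and $U,U'\in\Or(d)$, then $O\mapsto Z(UOU')$ is a volume function. For $d\ge2$, the restriction of $Z$ to $\{O:Ou=w\}$ is a volume function on $\Or(d-1)$. Indeed, in bases that begin with $u$ and $w$, the first column of $XO+Y$ is constant, and its segment joins the list of polytopes.

\subsection{The Face Formula}

Let $F$ range over the $m$-dimensional faces of $P_1+\dots+P_m$. The normal cone $N_F$ has dimension $d$. Let the columns of $U_F$ be an orthonormal basis for its span.

\begin{lemma}[Face Formula]\label{lem:face}
There are weights $\lambda_F\ge0$ such that, for every $T$ and almost every $v\in\R^d$,
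\begin{equation}\label{eq:face}
\Phi(T)=\sum_F\lambda_F\,|\det(T^{\top}U_F)|\;\mathbf 1\{v\in\inte T^{\top}N_F\}.
\end{equation}
The inequality $\ge$ holds for every $v$. With $\varphi$ the standard normal density on $\R^d$,
\begin{equation}\label{eq:flag}
\Phi(T)=\sum_F\lambda_F\det(T^{\top}U_F)^2\int_{N_F}\varphi(T^{\top}z)\,dz.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $T$ has rank $d$, with range $E$. Put $P:=\sum_it_iP_i$ with $t_i>0$. The normal fan of $P$ does not depend on the $t_i$, so we can use the same labels $F$ for its faces.

For almost every $y\in P|E^\perp$, the vertices of the fiber $P\cap(y+E)$ are its intersections with the $m$-faces $F$ that satisfy $y\in\inte(F|E^\perp)$. Identify $E$ with $\R^d$ by means of $T$. Then the normal cone of the fiber at such a vertex is $T^{\top}N_F$, and these cones tile $\R^d$. So, if $v$ avoids the boundaries of all the cones, almost every $y$ lies in the projection of exactly one face with $v\in\inte T^{\top}N_F$. Integrate over $y$:
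\[
\vol_m(P|E^\perp)=\sum_F\vol_m(F)\,\frac{|\det(T^{\top}U_F)|}{\det(T^{\top}T)^{1/2}}\;\mathbf 1\{v\in\inte T^{\top}N_F\}.
\]
Each face has the form $\sum_it_iF_i$ with $F_i$ a face of $P_i$, so $\vol_m(F)$ is a polynomial in the $t_i$ with nonnegative coefficients. Compare the coefficients of $t_1\cdots t_m$ and use~\eqref{eq:proj} to obtain~\eqref{eq:face}.

The inequality extends to every $v$ because the interiors are open. For~\eqref{eq:flag}, average over a standard normal $v$ and substitute $v=T^{\top}z$.
\end{proof}

\subsection{Consequences of Convexity}

\begin{lemma}[Uniform Bound]\label{lem:sup}
A normalized volume function on $\Or(d)$ satisfies $Z\le6^d$.
\end{lemma}

\begin{proof}
For subspaces $L,L'\subset\R^d$ of dimensions $k$ and $d-k$, with orthonormal bases $(x_i)$ and $(y_i)$, put $\psi(L,L'):=\Phi(Xx_1,\dots,Xx_k,Yy_1,\dots,Yy_{d-k})$. By the triangle inequality in each column, $Z(O)$ is at most a sum of $2^d$ values of $\psi$.

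Let $\bar\psi_k$ be the mean of $\psi$ over independent uniform $L,L'$. For independent uniform $U,U'\in\Or(d)$, we have $\E\Phi(XU+YU')=\E Z=1$. Multiply the last $d-k$ columns of $U$ and the first $k$ columns of $U'$ by random signs. Jensen's inequality, applied one column at a time, gives $\bar\psi_k\le1$.

Next, evaluate $\Phi$ at the columns $Xg_1,\dots,Xg_k,Yg_{k+1},\dots,Yg_d$, where the $g_i$ are independent standard normal vectors. By Jensen's inequality again, the mean does not increase if we project the first $k$ vectors onto $L$ and the rest onto $L'$. Therefore
\[
G_{k,k}\,G_{d-k,d-k}\,\psi(L,L')\le G_{d,k}\,G_{d,d-k}\,\bar\psi_k,
\quad\text{where}\quad G_{d,k}:=\prod_{i=d-k+1}^d\E\chi_i
\]
is the mean volume of the parallelotope spanned by $k$ standard normal vectors in $\R^d$. Since $\sqrt{i/2}\le\E\chi_i\le\sqrt i$, we get $\psi\le2^{d/2}\binom dk\le2^{3d/2}$. Finally, $2^{5/2}\le6$.
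\end{proof}

\begin{lemma}[Great Circles]\label{lem:circle}
Let $d\ge2$. Fix a unit vector $u$ and an orthonormal pair $w_0,w_1$, and put $w(\theta):=w_0\cos\theta+w_1\sin\theta$. There is a seminorm $q$ on $\R^3$ for which
\[
\tfrac12\,q(1,\cos\theta,\sin\theta)\le h(u,w(\theta))\le q(1,\cos\theta,\sin\theta)\quad\text{for all $\theta$.}
\]
\end{lemma}

\begin{proof}
Condition $O$ on $Ou=w_0$, and let $R_\theta$ be the rotation by $\theta$ in the plane of $w_0,w_1$. Then $h(u,w(\theta))=\E Z(R_\theta O)$. Put $u':=O^{\top}w_1$, and compute $Z(R_\theta O)$ in an orthonormal basis that begins with $u,u'$. The last $d-2$ columns do not depend on $\theta$. Writing $[\cdot,\cdot]$ for $\Phi$ as a function of the first two columns,
\[
Z(R_\theta O)=[x,\ y+Yu'],\quad\text{where}\quad x:=Xw(\theta)+Yu\quad\text{and}\quad y:=Xw(\theta+\pi/2).
\]
Composing $O$ with the reflection that negates $w_1$ preserves its distribution, negates $u'$, and does not change the bracket. The average of $[x,y+Yu']$ and $[x,y-Yu']$ lies between the maximum and the sum of $[x,y]$ and $[x,Yu']$. So it suffices to show that each of these two terms is a seminorm of $(1,\cos\theta,\sin\theta)$.

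This is clear for $[x,Yu']$. For the other term, let $J$ be the matrix with columns $Xw_0,Xw_1,Yu$. For $f,g\in\R^3$, the number $[Jf,Jg]$ depends only on the cross product $f\times g$. It is a seminorm of $f\times g$, since any two cross products can be written with a common first factor. For $[x,y]$, the cross product is $(-\cos\theta,-\sin\theta,1)$.
\end{proof}

\begin{corollary}[Entries and Small Values]\label{cor:entry}
Let $Z$ be a normalized volume function on $\Or(d)$ with $d\ge2$. For unit vectors $u,x$, for $\delta>0$, and for $w$ uniform on the sphere,
\begin{equation}\label{eq:entry}
\E\big[Z(O)\ip x{Ou}^2\big]\le C/d
\qquad\text{and}\qquad
\Prob\{h(u,w)\le\delta\}\le C\sqrt{d\delta}.
\end{equation}
\end{corollary}

\begin{proof}
Note that $\E_wh(u,w)=1$ for each $u$. Lemma~\ref{lem:circle} and trigonometric interpolation at three nodes give
\begin{equation}\label{eq:lagrange}
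h(u,w(\theta))\le2\sum_{i=1}^3h(u,w(\theta_i))\prod_{j\ne i}\Big|\frac{\sin((\theta-\theta_j)/2)}{\sin((\theta_i-\theta_j)/2)}\Big|.
\end{equation}

For the first claim, write $w=w_0\cos\theta+x\sin\theta$. Here $w_0\perp x$ is uniform, and $\theta\in[-\pi/2,\pi/2]$ is independent of $w_0$, with density proportional to $\cos^{d-2}\theta$. This density is at least $c\sqrt d$ on $|\theta|\le d^{-1/2}$. Average~\eqref{eq:lagrange} over nodes from three subintervals of this window whose lengths and mutual distances are at least $d^{-1/2}/3$. We obtain $h(u,w(\theta))\le C(1+d\theta^2)\,\E[h(u,w)\mid w_0]$. The claim follows because $\E[(1+d\theta^2)\theta^2]\le C/d$.

For the second claim, choose $w_0$ with $h(u,w_0)\ge1$, and use polar coordinates about $w_0$. The polar angle has density at most $C\sqrt d$. Suppose that $h\le\delta$ on a subset of a meridian with length $\eta$. This subset contains three nodes at mutual distances at least $\eta/3$. Then~\eqref{eq:lagrange} at $\theta=0$ yields $1\le C\delta/\eta^2$.
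\end{proof}

\subsection{Boosts}

Let $\Or(d,d)$ be the group that preserves the form $\|x\|^2-\|y\|^2$ on $\R^d\times\R^d$. For $g\in\Or(d,d)$ and $O\in\Or(d)$, write $g\binom OI=\binom{O_1}{O_2}$. Then $O_1^{\top}O_1=O_2^{\top}O_2$, so $O_2$ is invertible and $O_1O_2^{-1}\in\Or(d)$. Define
\[
Z_g(O):=|\det O_2|\;Z(O_1O_2^{-1})=\Phi(XO_1+YO_2).
\]
This is again a volume function, with $(X,Y)$ replaced by $(X,Y)g$. It is nonzero if $Z$ is, and $(Z_g)_{g'}=Z_{gg'}$. The block-diagonal subgroup $\Or(d)\times\Or(d)$ preserves the mean. Together with this subgroup, the \emph{boosts}
\[
g_A:=\exp\begin{pmatrix}0&A\\A^{\top}&0\end{pmatrix}\quad\text{for $A\in\R^{d\times d}$}
\]
generate $\Or(d,d)$.

Let $\partial_A$ denote differentiation along the vector field $A-OA^{\top}O$ on $\Or(d)$. The one-parameter group $Z\mapsto Z_{g_{sA}}$ has generator $\ip AO+\partial_A$. The vector field is twice the gradient of the linear function $\ip AO$, so its divergence is $-(d-1)\ip AO$. Passing to adjoints, we find that
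\begin{equation}\label{eq:adjoint}
\E[Z_{g_{sA}}\psi]=\E[Z\,e^{sL_A}\psi],\quad\text{where}\quad L_A:=d\ip AO-\partial_A.
\end{equation}
Explicitly, $e^{sL_A}\psi(O)=|\det O_2|^{-d}\,\psi(O_1O_2^{-1})$, where $O_1,O_2$ are formed with $g=g_{-sA}$. Indeed, this formula defines a one-parameter group with generator $L_A$. In particular, $\E Z_g$ is a smooth function of $g$.

\section{From One-Column Bounds to Concentration}\label{sec:mart}

We prove a slightly more general form of Theorem~\ref{thm:mixed}, which also covers the kinematic formula.

\begin{theorem}[Partial Rotations]\label{thm:general}
Let $j\ge0$ and $k+l=n+j$. Consider convex bodies $K_1,\dots,K_k\subset\R^{n+j}$ and $M_1,\dots,M_l\subset\R^n$, where $\R^n$ is identified with $\R^n\times\{0\}$. For $O\in\Or(n)$, put $Z(O):=V(K_1,\dots,K_k,OM_1,\dots,OM_l)$. If $\E Z>0$, then
\begin{equation}\label{eq:moments}
\E(Z/\E Z)^2\le n^C\quad\text{and}\quad\E(Z/\E Z)^{-1/20}\le n^C.
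\end{equation}
\end{theorem}

Theorem~\ref{thm:mixed} is the case $j=0$. The mean is given by~\eqref{eq:mean-mixed}, conditioning on $\SO(n)$ at most doubles each moment, and the tail bounds follow from Markov's inequality.

\subsection{Reduction to a One-Column Bound}

The main input is the next statement, whose proof begins in Section~\ref{sec:onecol}.

\begin{proposition}[One-Column Bound]\label{prop:onecol}
Let $h$ be the marginal of a normalized volume function on $\Or(d)$ with $d\ge2$. For independent uniform $u,w$,
\[
\E h^2\le1+C/d\quad\text{and}\quad\E h^{-1/10}\le1+C/d.
\]
\end{proposition}

By continuity of mixed volumes and Fatou's lemma, it suffices to prove Theorem~\ref{thm:general} for polytopes. Let $\iota:\R^n\to\R^{n+j}$ be the inclusion. In $\R^{n+j}\times\R^n$, use the polytopes $K_i\times\{0\}$ and $\{0\}\times M_i$, and the matrix
\begin{equation}\label{eq:T}
T=XO+Y:=\binom{-\iota O}{I}.
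\end{equation}
The range of $T$ is the kernel of the map $(x,y)\mapsto x+\iota Oy$, whose Jacobian on the orthogonal complement of the kernel is $2^{n/2}$. By~\eqref{eq:proj}, the function $Z$ is a constant multiple of $\Phi(T)$. Thus $Z$ is a volume function on $\Or(n)$.

Revealing columns will determine $O$ only up to a reflection. To pass between the two components of the group, we use the product structure of this particular volume function. Write $R_u:=I-2uu^{\top}$.

\begin{lemma}[Reflections]\label{lem:reflect}
Let $Z$ be as in Theorem~\ref{thm:general}, for polytopes. Fix $O$ with $Z(O)>0$. For $u$ uniform on the sphere,
\[
\E_u\big(Z(O)/Z(OR_u)\big)^{1/2}\le C\sqrt n.
\]
\end{lemma}

\begin{proof}
Put $p_F:=\det(T^{\top}U_F)$. Draw a pair $(F,z)$, with $z\in N_F$, from the probability density proportional to $\lambda_Fp_F^2\varphi(T^{\top}z)$. By~\eqref{eq:face}, the vector $T^{\top}z$ is standard normal, so we may take $u:=T^{\top}z/\|T^{\top}z\|$. Given $u$, the face $F$ has probability $\lambda_F|p_F|\mathbf 1\{u\in\inte T^{\top}N_F\}/\Phi(T)$. Write
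\[
T^{\top}z=x+y,\qquad x:=O^{\top}X^{\top}z,\qquad y:=Y^{\top}z,\qquad r:=\frac{\|y\|^2-\|x\|^2}{\|x+y\|^2}.
\]
Replacing $O$ by $OR_u$ changes $T$ into $T':=T-2XOuu^{\top}$. A direct computation gives $T'^{\top}z=r\,T^{\top}z$, and the rank-one update formula gives $\det(T'^{\top}U_F)=r\,p_F$. So, if $r\ne0$, the interior of $T'^{\top}N_F$ contains $u$ or $-u$. Apply the inequality in Lemma~\ref{lem:face} to $T'$ with $v=u$ and with $v=-u$, and add:
\[
2Z(OR_u)\ge Z(O)\,\E\big[\,|r|\;\big|\;u\big].
\]
By Jensen's inequality, it now suffices to prove $\E|r|^{-1/2}\le C\sqrt n$. This follows from
\begin{equation}\label{eq:anti}
\Prob\{|r|\le\eps\}\le Cn\eps\quad\text{for $0<\eps\le1/(4n)$.}
\end{equation}

The sum of our polytopes is a Cartesian product. Hence $N_F$ is a product of two cones, with dimensions $d_1+d_2=n$. By~\eqref{eq:T}, the vector $x$ depends only on the first component of $z$, and $y$ only on the second. If $d_1d_2=0$, then $|r|=1$. Otherwise, $x$ and $y$ are linearly independent almost surely, because $p_F\ne0$.

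Condition on $F$ and on the unit vectors $\hat x,\hat y$ along $x,y$. Write $\|x\|=\sigma(1-t)$ and $\|y\|=\sigma(1+t)$. Then $\|x+y\|^2=\sigma^2(\beta^2+\gamma^2t^2)$, where $\beta:=\|\hat x+\hat y\|\in(0,2]$ and $\gamma:=\|\hat x-\hat y\|\le2$. Use polar coordinates in both cones and integrate out $\sigma$. The conditional density of $t\in(-1,1)$ is proportional to
\[
(1-t)^{d_1-1}(1+t)^{d_2-1}(\beta^2+\gamma^2t^2)^{-n/2}.
\]
It varies by a bounded factor on $|t|\le\beta/(4n)$, so it is at most $Cn/\beta$ there. On the other hand,
\[
|r|\ge\frac{|\,\|y\|-\|x\|\,|}{\|x+y\|}\ge\frac{2|t|}{\beta+2|t|}.
\]
Thus $|r|\le\eps$ forces $|t|\le\eps\beta$, which proves~\eqref{eq:anti}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general} from Proposition~\ref{prop:onecol}]
Normalize so that $\E Z=1$. Let $u_1,\dots,u_n$ be a uniformly random orthonormal basis, independent of $O$. Define
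\[
Z_d:=\E[Z(O)\mid u_i,\,Ou_i\text{ for }i>d].
\]
Given this information, the rest of $O$ is uniform on a copy of $\Or(d)$, where $Z$ is a volume function with mean $Z_d$. The ratio $Z_{d-1}/Z_d$ is the marginal of the normalized version of this function, evaluated at a uniform pair. Starting from $Z_n=1$, Proposition~\ref{prop:onecol} shows that each $Z_d$ is almost surely positive and that
\[
\max\big\{\E Z_1^2,\ \E Z_1^{-1/10}\big\}\le\prod_{d=2}^n(1+C/d)\le n^C.
\]

Now $Z_1=\frac12(Z(O)+Z(OR_{u_1}))$. Hence $Z\le2Z_1$, which gives the second moment bound. The pair $(O,OR_{u_1})$ is exchangeable. So Lemma~\ref{lem:reflect} implies that $Z>0$ almost surely and that $\E(Z_1/Z)^{1/2}\le C\sqrt n$. By the Cauchy--Schwarz inequality,
\[
\E Z^{-1/20}\le\big(\E Z_1^{-1/10}\big)^{1/2}\big(\E(Z_1/Z)^{1/10}\big)^{1/2}\le n^C.\qedhere
\]
\end{proof}

\section{From Barycenters to One-Column Bounds}\label{sec:onecol}

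The \emph{barycenter} of a nonzero volume function is the matrix $\Theta(Z):=\E[Z(O)\,O]/\E Z$. Proposition~\ref{prop:onecol} is a consequence of the following estimate, which we prove in Section~\ref{sec:bary}.

\begin{proposition}[Barycenter Bound]\label{prop:bary}
Every nonzero volume function on $\Or(d)$ satisfies $\|\Theta(Z)\|^2\le C/d$.
\end{proposition}

\subsection{Higher Harmonics}

Fix a normalized volume function $Z$ on $\Or(d)$ with $d\ge3$. Let $\rho_j$ be the representation of $\Or(d)$ on the space $\mathcal H_j$ of spherical harmonics of degree $j$. Its dimension $D_j$ is at least $\binom{j+d-2}j$. Put $\Theta_j:=\E[Z(O)\rho_j(O)]$.

Because the barycenter bound holds for all boosts of $Z$, it controls every $\Theta_j$. To see this, we need a standard consequence of the logarithmic Sobolev inequality~\cite[Chap.~5]{Mec}.

\begin{fact}[Concentration on the Rotation Group]\label{fact:conc}
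For $d\ge3$, let $f$ be an $L$-Lipschitz function on $\SO(d)$, in the Riemannian metric induced by the Frobenius norm. Then $\E e^{f-\E f}\le e^{CL^2/d}$.
\end{fact}

\begin{lemma}[Smoothing]\label{lem:smooth}
For $\eps\in(0,1)$, we have $\sum_jD_j\,\eps^{2j}\|\Theta_j\|^2\le C_\eps$, where $C_\eps$ depends only on $\eps$.
\end{lemma}

\begin{proof}
Let $k_\eps$ be the probability density on $\Or(d)$ proportional to $\det(I-\eps O)^{-d}$. Form the convolution $Z^\eps(Q):=\E[Z(O)\,k_\eps(Q^{\top}O)]$ for $Q\in\Or(d)$. Choose $s$ with $\tanh s=\eps$, and note that
\[
g_{sQ}=\begin{pmatrix}I\cosh s&Q\sinh s\\Q^{\top}\sinh s&I\cosh s\end{pmatrix}.
\]
By~\eqref{eq:adjoint}, the function $Z^\eps(Q)$ is a constant multiple of $\E Z_{g_{sQ}}$.

Let $Q$ move along a curve in $\Or(d)$, and put $g=g_{sQ}$. The upper right block of $g^{-1}\dot g$ is $A=\dot Q\cosh s\sinh s$. The diagonal blocks do not affect the mean. So~\eqref{eq:adjoint} shows that the derivative of $\log Z^\eps$ along the curve is $d\ip A{\Theta(Z_g)}$. By Proposition~\ref{prop:bary}, the function $\log Z^\eps$ is $C_\eps\sqrt d$-Lipschitz on each component. Apply Fact~\ref{fact:conc} on each component, and recall that $\E Z^\eps=1$. We obtain $\E(Z^\eps)^2\le C_\eps$.

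The density $k_\eps$ is a class function, so convolution multiplies $\Theta_j$ by the scalar $c_j:=\E[k_\eps\tr\rho_j]/D_j$. By Schur orthogonality, $\sum_jD_jc_j^2\|\Theta_j\|^2\le C_\eps$. It remains to show that $c_j\ge\eps^j$.

Let $\Or(d)$ act on matrices $W\in\R^{d\times d}$ by left multiplication. Let $n_{j,r}$ be the dimension of the space of equivariant polynomial maps $\R^{d\times d}\to\mathcal H_j$ that are homogeneous of degree $r$. Molien's formula reads
\[
\E\big[\det(I-\eps O)^{-d}\tr\rho_j(O)\big]=\sum_rn_{j,r}\,\eps^r.
\]
For $\eta$ in a basis of $\mathcal H_j$, let $\Psi_\eta(W)$ be the projection onto $\mathcal H_j$ of the function $x\mapsto\eta(W^{\top}x)$. These $D_j$ maps are equivariant of degree $j$. Since $\Psi_\eta(I)=\eta$, their values are linearly independent near $W=I$. So the maps are linearly independent over the ring of invariant polynomials. Hence $n_{j,r+j}\ge D_j\,n_{0,r}$, and $c_j\ge\eps^j$ follows.
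\end{proof}

\subsection{Proof of Proposition~\ref{prop:onecol}}

For $d=2$, use Lemma~\ref{lem:sup} and Corollary~\ref{cor:entry}. Assume $d\ge3$.

For spherical harmonics $\eta,\eta'$, we have $\E[h(u,w)\eta(u)\eta'(w)]=\E[Z(O)\eta(u)\eta'(Ou)]$. This vanishes when the degrees differ, and it is a matrix entry of $\Theta_j$ when both degrees equal $j$. Therefore $h=1+h_1+h_2$, an orthogonal decomposition in which
\[
h_1(u,w)=d\ip w{\Theta(Z)u}\quad\text{and}\quad\E h_2^2=\sum_{j\ge2}\|\Theta_j\|^2.
\]
Proposition~\ref{prop:bary} gives $\E h_1^2=\|\Theta(Z)\|^2\le C/d$ and $\E h_1^4\le9\|\Theta(Z)\|^4\le C/d^2$.

To bound $h_2$, set $J:=24d$ and $\eps:=2^{-1/48}$. Then $\binom{J+d-2}J\ge24^{d-2}$ and $\eps^{-2J}=2^d$. By Schur orthogonality and Lemma~\ref{lem:sup},
\[
\sum_{j>J}\|\Theta_j\|^2\le\frac{\E Z^2}{24^{d-2}}\le\frac{6^d}{24^{d-2}}\le\frac C{d^2}.
\]
The sequence $\eps^{-2j}\big/\binom{j+d-2}j$ is log-convex in $j$. Its maximum on $2\le j\le J$ occurs at an endpoint, so it is at most $C/d^2$. Lemma~\ref{lem:smooth} now gives $\sum_{2\le j\le J}\|\Theta_j\|^2\le C/d^2$. Thus $\E h_2^2\le C/d^2$, and the bound for $\E h^2$ follows.

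The same estimates give $\Prob\{h<1/2\}\le4^4\,\E h_1^4+4^2\,\E h_2^2\le C/d^2$. Corollary~\ref{cor:entry} gives $\E h^{-1/4}\le C\sqrt d$. By H\"older's inequality,
\[
\E\big[h^{-1/10}\mathbf 1\{h<1/2\}\big]\le(C\sqrt d)^{2/5}(C/d^2)^{3/5}\le C/d.
\]
Finally, take the expectation of the pointwise bound
\[
h^{-1/10}\le1-\tfrac1{10}(h-1)+C(h-1)^2+h^{-1/10}\mathbf 1\{h<1/2\}.
\]
This completes the proof.\qed

\section{Volume Functions: Barycenter Bound}\label{sec:bary}

This section proves Proposition~\ref{prop:bary}. Since $\|\Theta\|^2\le d$, we may assume $d\ge5$.

\subsection{Squared Determinants}

The formula~\eqref{eq:flag} leads us to densities that are squares of determinants. Let $\wedge^jO$ be the matrix of $j\times j$ minors of $O$.

\begin{lemma}[Minors under a Squared Determinant]\label{lem:det}
Let $d\ge4$ and $X,Y\in\R^{d\times d}$. Suppose that $p(O):=\det(XO+Y)$ satisfies $\E p^2=1$. Then, for $j=1,2$,
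\[
\big\|\E[p^2\wedge^jO]\big\|\le2(j+1)\binom{\lceil d/2\rceil}j^{-1/2}.
\]
\end{lemma}

\begin{proof}
After a row operation, the rows of $(X,Y)$ are orthogonal and of equal length. Then $XX^{\top}$ and $YY^{\top}$ commute. So, after a further row operation and a substitution $O\mapsto UOU'$, we may assume that $X$ and $Y$ are diagonal, with nonnegative entries $x_i$ and $y_i$. Writing $x_J:=\prod_{i\in J}x_i$,
\[
p(O)=\sum_Jx_Jy_{J^c}\det O_{JJ}.
\]
Conjugation by diagonal sign matrices preserves $p$, so the matrix $\E[p^2\wedge^jO]$ is diagonal.

The number $\E[\det O_{II}\det O_{JJ}\det O_{KK}]$ is a diagonal entry of the orthogonal projector onto the invariant tensors in $\wedge^{|I|}\otimes\wedge^{|J|}\otimes\wedge^{|K|}$. Sign changes show that an invariant tensor is supported on the triples with $K=I\triangle J$. Permutations act transitively on such triples with given sizes. So the invariants span at most a line, and their coordinates on these triples have equal magnitude. The expectation is therefore zero unless $K=I\triangle J$. In that case, it is nonnegative and at most the reciprocal of the number of triples, with equality if $I=\emptyset$.

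The case $I=\emptyset$ shows that the weights $\pi(J):=x_J^2y_{J^c}^2\big/\binom d{|J|}$ sum to one. Now fix $I$ with $|I|=j$. Write $J=S\cup G$ with $S\subset I$ and $G\subset I^c$. The number of triples is
\[
\frac{d!}{|S|!\,(j-|S|)!\,|G|!\,(d-j-|G|)!}.
\]
The coefficient $x_Jy_{J^c}x_Ky_{K^c}$ does not depend on $S$, and $\sum_S|S|!\,(j-|S|)!=(j+1)!$. Rearranging the factorials, we obtain
\[
\big|\E[p^2\det O_{II}]\big|\le(j+1)\sum_{G\subset I^c}\bigg[\frac{\pi(G)}{\binom{d-|G|}j}\bigg]^{1/2}\bigg[\frac{\pi(G\cup I)}{\binom{|G|+j}j}\bigg]^{1/2}.
\]
Split the sum according to whether $|G|\le d/2$, and apply the Cauchy--Schwarz inequality to each part. In the first part, the first brackets sum over $G$ to at most $\binom{\lceil d/2\rceil}j^{-1}$, while the second brackets sum over $G$ and $I$ to at most one. In the other part, the roles are reversed. The claim follows.
\end{proof}

\subsection{Second-Order Minors}

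For a square matrix $S$, put $\sigma_2(S):=\tr\wedge^2S=\frac12((\tr S)^2-\tr S^2)$. If the barycenter were large and $O$ behaved like it, then $\sigma_2(A^{\top}O)$ would be quadratic in the size of the barycenter. The next lemma gives a linear bound.

\begin{lemma}[Second-Order Minors]\label{lem:minor}
Let $Z$ be a normalized volume function on $\Or(d)$, and let $\nu$ be the probability measure with density $Z$. If $\|A\|=1$, then
\begin{equation}\label{eq:minor}
\int\sigma_2(A^{\top}O)\,d\nu\le\frac C{\sqrt d}\int|\ip AO|\,d\nu+\frac Cd.
\end{equation}
\end{lemma}

\begin{proof}
Insert $T=XO+Y$ into~\eqref{eq:flag}. For fixed $F$ and $z$, the determinant has the form $p(O)=\det(X'O+Y')$ with square matrices $X',Y'$. The factor $\varphi(T^{\top}z)$ depends on $O$ only through $\ip{X^{\top}z}{OY^{\top}z}$, hence only through $Oy$ for one unit vector $y$. Conditioning on $Oy$, we see that $\nu$ is a mixture of probability measures, each with density proportional to some $p^2$ on some set $\{O:Oy=w\}$.

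Fix one component, with expectation $\E'$. Write $O=wy^{\top}+O'$, where $O'$ is an isometry from $y^\perp$ onto $w^\perp$. In bases that begin with $y$ and $w$, the first column of $X'O+Y'$ is constant. Eliminating it shows that $p$ is a constant multiple of a determinant of the same type on $\Or(d-1)$. By Lemma~\ref{lem:det},
\[
\|\E'O'\|\le C/\sqrt d\quad\text{and}\quad\|\E'\wedge^2O'\|\le C/d.
\]
The matrix $wy^{\top}$ has rank one, so
\[
\sigma_2(A^{\top}O)=\ip{\wedge^2A}{\wedge^2O'}+\ip A{wy^{\top}}\ip A{O'}-\ip{Ayw^{\top}A}{O'}.
\]
Take the expectation, and then substitute $wy^{\top}=\E'O-\E'O'$:
\begin{align*}
\E'\sigma_2(A^{\top}O)&\le\frac Cd+\frac C{\sqrt d}\big(|\ip A{wy^{\top}}|+\|A^{\top}wy^{\top}A^{\top}\|\big)\\
&\le\frac Cd+\frac C{\sqrt d}\,\E'\big(|\ip AO|+\|A^{\top}OA^{\top}\|\big).
\end{align*}
Average over the mixture. The singular value decomposition of $A$ and the first bound in~\eqref{eq:entry} give $\int\|A^{\top}OA^{\top}\|^2\,d\nu\le C/d$, which completes the proof.
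\end{proof}

\subsection{A Maximum Principle}

Let $\mathcal P$ be the weak closure of the set of probability measures whose densities are normalized volume functions on $\Or(d)$. This set is compact. Each member satisfies~\eqref{eq:minor} and the first bound in~\eqref{eq:entry}. The set is invariant under $O\mapsto UOU'$. By~\eqref{eq:adjoint}, it is also invariant under the weakly continuous maps $\nu\mapsto\nu_{sE}$ given by
\[
\int\psi\,d\nu_{sE}:=\frac{\int e^{sL_E}\psi\,d\nu}{\int e^{sL_E}1\,d\nu}\quad\text{for $E\in\R^{d\times d}$.}
\]

Choose $\nu\in\mathcal P$ whose barycenter $\Theta:=\int O\,d\nu$ has maximal norm $\mu$. We may assume that $\mu>0$ and that $\Theta=\mu A$, where $A$ is diagonal with entries $\alpha_i\ge0$ and $\|A\|=1$. Introduce the symmetric bilinear form
\[
H(E,E'):=d\Cov_\nu\big(\ip EO,\ip{E'}O\big)-\ip E{E'}+\int\tr(E'^{\top}OE^{\top}O)\,d\nu.
\]
Let $\|H\|$ be its Hilbert--Schmidt norm.

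\begin{lemma}[Extremal Covariance]\label{lem:max}
We have $H(A,A)=0$ and $\|H\|^2\le2d\mu^2$.
\end{lemma}

\begin{proof}
Let $\Theta_E'$ and $\Theta_E''$ be the derivatives at $s=0$ of the barycenter of $\nu_{sE}$. The quotient rule gives
\[
\Theta_E'=\int(L_EO-\Theta\,L_E1)\,d\nu,\qquad
\Theta_E''=\int(L_E^2O-\Theta\,L_E^21)\,d\nu-2d\ip E\Theta\,\Theta_E'.
\]
The first formula says that $\ip{E'}{\Theta_E'}=H(E,E')$. By maximality, for every $E$,
\begin{equation}\label{eq:max}
\ip\Theta{\Theta_E'}=0\quad\text{and}\quad\|\Theta_E'\|^2+\ip\Theta{\Theta_E''}\le0.
\end{equation}
In particular, $H(A,A)=0$.

Now let $E$ run through the matrix units $E_{ik}$. Direct computation gives
\[
\sum_E\ip EO^2=d,\qquad\sum_E\ip EO\,\partial_E=\partial_O=0,\qquad\sum_E\partial_E\ip EO=d^2-d.
\]
Therefore $\sum_EL_E^2=d^2+\sum_E\partial_E^2$. Moreover,
\[
\sum_E\partial_E^2O=\sum_E\big(2OE^{\top}OE^{\top}O-EE^{\top}O-OE^{\top}E\big)=-2(d-1)O.
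\]
Using the first relation in~\eqref{eq:max}, we find that $\sum_E\ip\Theta{\Theta_E''}=-2(d-1)\mu^2$. Sum the second relation in~\eqref{eq:max} over $E$ to finish.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bary}}

Since $H(A,A)=0$ and $|\tr(A^{\top}OA^{\top}O)|\le1$, we have $\Var_\nu\ip AO\le2/d$. Hence $\int|\ip AO|\,d\nu\le\mu+\sqrt{2/d}$. The inequality~\eqref{eq:minor} becomes
\begin{equation}\label{eq:upper}
\int\sigma_2(A^{\top}O)\,d\nu\le\frac{C\mu}{\sqrt d}+\frac Cd.
\end{equation}
On the other hand, for $i\ne k$, the definition of $H$ gives
\[
H(E_{ii},E_{kk})-H(E_{ik},E_{ki})=(d-1)\int(O_{ii}O_{kk}-O_{ik}O_{ki})\,d\nu-d\mu^2\alpha_i\alpha_k.
\]
Multiply by $\alpha_i\alpha_k$, sum over $i\ne k$, and apply the Cauchy--Schwarz inequality to the left-hand side:
\[
d\mu^2\Big(1-\sum_i\alpha_i^4\Big)\le2(d-1)\int\sigma_2(A^{\top}O)\,d\nu+2\|H\|.
\]
By~\eqref{eq:upper} and Lemma~\ref{lem:max}, the right-hand side is at most $C\sqrt d\,\mu+C$. By~\eqref{eq:entry}, we also have $\mu^2\sum_i\alpha_i^4\le\max_i\Theta_{ii}^2\le C/d$. We conclude that
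\[
d\mu^2\le C\sqrt d\,\mu+C,
\]
so $\mu^2\le C/d$. This proves Proposition~\ref{prop:bary} and, with it, Theorems~\ref{thm:general} and~\ref{thm:mixed}.\qed

\section{Moving Bodies: Typical Rotations}\label{sec:moving}

\subsection{Proof of Theorem~\ref{thm:formulas}}

The bounds~\eqref{eq:moments} persist under nonnegative mixtures, because $t^2$ and $t^{-1/20}$ are convex. We express both quantities in the theorem through such mixtures.

The rotation volume $a_i(sK+tOM)$ is a polynomial in $s,t$. Its coefficients are positive multiples of $V(K[r],B[n-i],OM[i-r])$, to which Theorem~\ref{thm:general} applies.

For intersections, put $j:=n-i$. By Kubota's formula~\cite[Thm.~6.2.2]{SW}, the functional $b_i$ is a positive multiple of the mean volume of the projection onto a uniformly random $j$-dimensional subspace $L$. Identify $L$ with $\R^j$, and set $K_L:=\{(y,y|L):y\in K\}\subset\R^{n+j}$. The slice of $sK_L+tO(-M)$ over $x\in\R^n$ is $(sK\cap(tOM+x))|L$. By Fubini's theorem,
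\[
\int_{\R^n}\vol_j\big((sK\cap(tOM+x))|L\big)\,dx=\vol_{n+j}\big(sK_L+tO(-M)\big).
\]
So the translation integral is also a polynomial in $s,t$. Each coefficient is a mixture over $L$ of functions covered by Theorem~\ref{thm:general}.

Altogether, there are at most $3(n+1)^2$ coefficients. Those with mean zero vanish identically. By Markov's inequality and a union bound, with probability at least $1-\alpha$ on $\SO(n)$, every coefficient is within a factor $(n/\alpha)^C$ of its mean over $\Or(n)$. Sum the coefficients and invoke Fact~\ref{fact:mean}.\qed

\subsection{Proof of Theorem~\ref{thm:phase}}

Apply Theorem~\ref{thm:formulas} with $\alpha=1/n$, so that $\Lambda=n^{C}$. We treat sums and intersections together. Let $S:=I_K+I_M$, where the summands are independent, with distributions proportional to $(a_i)$ in the first case and to $(b_i)$ in the second. Put $q(i):=\Prob\{S=i\}$. By Fact~\ref{fact:LT}, the sequence $q$ is log-concave with no internal zeros, and
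\begin{equation}\label{eq:S}
\Prob\{|S-\Delta|\ge t\}\le4e^{-t^2/(24n)}.
\end{equation}
Theorem~\ref{thm:formulas} shows that $R(O)$ is within a factor $\Lambda$ of $\Prob\{S\le n\}$. Claim~(1) follows from~\eqref{eq:S}.

Let $i_0$ be a mode of $q$, so $q(i_0)\ge1/(2n+1)$. By~\eqref{eq:S}, there is a number $t\le C\sqrt{n\log n}$ such that $|i_0-\Delta|\le t$ and
\[
q(i)\le\Lambda^{-2}n^{-5}q(i_0)\quad\text{whenever $|i-i_0|\ge t$.}
\]
Put $i_*:=\min\{i_0,n\}$. Then $q(i_*)>0$, because the support of $q$ begins at $0$ in the first case and at $2n-\dim K-\dim M$ in the second. If $i_0>n$, log-concavity gives $q(i)/q(n)\le q(i+i_0-n)/q(i_0)$ for $i\le n$. In either event,
\[
q(i)\le\Lambda^{-2}n^{-5}q(i_*)\quad\text{for all $i\le n$ with $|i-i_*|\ge t$.}
\]

By Theorem~\ref{thm:formulas}, these indices carry at most a fraction $n^{-3}$ of $\mathring W(K+OM)$. So $\mathring\delta(K+OM)$ is within $t+1$ of $i_*$, which proves Claim~(2).

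In the second case, the same indices carry at most a fraction $n^{-3}$ of $\bar W(K\cap(OM+x))$ on average over $x$. By Markov's inequality, the fraction is at most $n^{-2}$ with probability at least $1-1/n$. Claim~(3) follows.\qed

\section{Conclusions and Outlook}

The rotation mean formula and the kinematic formula describe individual rotations, up to a polynomial factor, for all pairs of convex bodies. The proof treats a mixed volume as a probability density on the orthogonal group. The resulting class of densities is stable under conditioning and under boosts, and this stability turns one estimate for the barycenter into a bound on the whole distribution.

Three questions remain open here. First, the argument does not identify the best exponent. Example~\ref{ex:cubes} suggests that $Z\ge n^{-1/4-o(1)}$ with probability tending to one. Second, iterating Theorem~\ref{thm:mixed} over $r$ independent rotations costs a factor $n^{Cr}$, and one would like to know whether a single polynomial factor suffices. Third, our results on intersections involve a translation. The volume of $K\cap OM$ for symmetric bodies is not covered, because we have no analog of the face formula for it.

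\end{document}
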